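\documentclass[11pt,letterpaper]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\defeq}{\vcentcolon=}

\title{Submodular Function Minimization\\with Near-Linear Certificates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the value-query model, a submodular function $f:2^V\to\R$ on $n$ elements can be
inspected only by evaluating it on chosen sets. Cut queries, directed or undirected, are
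a special case. The published bounds on the deterministic query complexity of minimizing
$f$ are $\Omega(n\log n)$ and $O(n^2\log n)$. The quadratic upper bound has persisted even
for the easier task of \emph{proving} that a given set is optimal: the classical
certificate, which goes back to Edmonds (1970), can involve $\Theta(n^2)$ values of $f$.

We show that the minimum of \emph{every} real-valued submodular function is certified by
at most $n(\lceil\log_2 n\rceil+2)$ of its values. This determines the nondeterministic
query complexity of submodular function minimization up to a logarithmic factor, and it
is optimal up to a constant factor among certificates of Edmonds' form. As a consequence,
the global minimum cut of every symmetric submodular function is certified by
$O(n\log^3 n)$ values.
\end{abstract}

\section{Introduction}

How much of a function must be read before its minimum is determined? For submodular
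function minimization (SFM), this question is still poorly understood. The input is a
submodular function $f:2^V\to\R$ with $|V|=n$, and a query reveals $f(S)$ for one set $S$.
Rubinstein, Schramm, and Weinberg \cite{RSW18} proposed studying the question on the cut
functions of graphs. Khanna, Putterman, and Song \cite{KPS26} recently gave an
$O(n\log^3n)$-query algorithm for reachability in directed acyclic graphs, motivated in
part by what directed cut functions might reveal about SFM. Subquadratic algorithms for
reachability in general directed graphs appear in \cite{BTN26,FMS26}.

For a general submodular function there is no graph in which to exhibit a path or a flow.
The standard substitute is the following. Assume $f(\varnothing)=0$. An ordering
$\sigma=(v_1,\ldots,v_n)$ of $V$ has \emph{prefixes} $P_i=\{v_1,\ldots,v_i\}$ for
$0\le i\le n$, and its \emph{greedy vector} $g^\sigma\in\R^V$ is given by
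\[
  g^\sigma(v_i)\defeq f(P_i)-f(P_{i-1}).
\]
Every convex combination $y$ of greedy vectors satisfies
$\min_S f(S)\ge\sum_v\min\{y(v),0\}$, and Edmonds \cite{Edm70} showed that some such $y$
gives equality. By Carath\'eodory's theorem, $n$ orderings suffice. Each has $n+1$
prefixes, so $O(n^2)$ values certify the minimum. The combinatorial algorithms for SFM
are built around this representation \cite{Cun85,Sch00,IFF01}.

Algorithms have essentially caught up with this certificate. Jiang \cite{Jia22} minimizes
a real-valued submodular function with $O(n^2\log n)$ queries, and Ene and Nguyen
\cite{EN26} use $\Ot(n^2)$ queries in strongly polynomial time. Lower bounds are far
smaller. The cut dimension method and its refinements give bounds of about $2n$
\cite{GPRW20,LLSZ21}, and an adaptive adversary gives $\Omega(n\log n)$ for deterministic
algorithms \cite{CGJS22}.

The queries made by any deterministic algorithm form a certificate. A function with no
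short certificate would therefore explain the quadratic upper bounds at once. For
weighted undirected graphs, Lee \cite{Lee26} recently ruled this out: $O(n)$ cut queries
certify a maximum $s$--$t$ flow value, and $O(n\log^2n)$ cut queries certify the global
minimum cut value. These certificates assume that the oracle comes from a graph. To our
knowledge, no subquadratic bound was known for arbitrary real-valued submodular functions.
This leaves a basic question:
\begin{quote}
  \emph{How many values of a submodular function are needed to prove that a given set
  minimizes it?}
\end{quote}
We answer this question up to a logarithmic factor.

\paragraph{Our Results}

Our first theorem says that near-linearly many values always suffice. It makes no
assumption on the range or the precision of the values.

\begin{theorem}[Certificates for SFM]\label{thm:certificate}
Let $f:2^V\to\R$ be submodular with $|V|=n\ge2$, and let $S^*$ be a minimizer of $f$.
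There is a family $\cQ\ni S^*$ of at most $n(\lceil\log_2n\rceil+2)$ sets such that $S^*$
minimizes every submodular function that agrees with $f$ on $\cQ$.
\end{theorem}

Some functions need $n$ sets (Lemma~\ref{lem:lower}). The certificate in
Theorem~\ref{thm:certificate} is still a convex combination of greedy vectors, and it may
still use $n$ orderings. The saving comes from choosing orderings that share almost all
of their prefixes. This can be done for every point of the \emph{base polytope} $B(f)$,
the convex hull of the greedy vectors.

\begin{theorem}[Carath\'eodory's theorem with few prefixes]\label{thm:decomposition}
Let $f:2^V\to\R$ be submodular with $f(\varnothing)=0$ and $|V|=n\ge2$.
\begin{enumerate}[label=(\roman*),nosep]
  \item Every $y\in B(f)$ is a convex combination of the greedy vectors of at most $n$
  orderings that have fewer than $n(\lceil\log_2n\rceil+2)$ distinct prefixes in total.
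  \item If $f$ and $y$ are integral and $|f|\le M$, such a combination can be found in
  oracle time polynomial in $n$ and $\log(2M)$.
\end{enumerate}
For every $n\ge2$ there are $f$ and $y$ for which at least $n\ln n$ prefixes are necessary.
\end{theorem}

A function is \emph{symmetric} if $f(S)=f(V\setminus S)$ for all $S$. The interesting
problem is then the global minimum cut, that is, the minimum over
$\varnothing\ne S\ne V$. Theorem~\ref{thm:certificate} does not apply to it directly, but
polylogarithmically many applications suffice. This extends Lee's result from graphs to
all symmetric submodular functions, at the cost of one logarithm.

\begin{theorem}[Certificates for global minimum cut]\label{thm:symmetric}
For every symmetric submodular $f:2^V\to\R$ with $|V|=n\ge2$, there is a family $\cQ$ of
$O(n\log^3n)$ sets such that every symmetric submodular function that agrees with $f$ on
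$\cQ$ has the same global minimum cut value as $f$.
\end{theorem}

Theorem~\ref{thm:certificate} also limits how lower bounds can be proved.

\begin{corollary}\label{cor:barrier}
Let $f$ be submodular on $n\ge2$ elements, and let $f'$ be drawn from any distribution on
submodular functions whose minimum value differs from that of $f$. Then some fixed set
$Q$ satisfies
\[
  \Pr[f'(Q)\ne f(Q)]\ge\frac1{n(\lceil\log_2n\rceil+2)}.
\]
\end{corollary}

In particular, an argument that fixes one function and shows that few queries cannot
exclude all of its perturbations can never give more than $O(n\log n)$. The cut dimension
method is an argument of this kind.

\paragraph{Technical overview.}
Call a set $S$ \emph{tight} for $p\in B(f)$ if $\sum_{v\in S}p(v)=f(S)$. A chain of tight
sets divides $V$ into blocks, and $p$ can be decomposed separately inside each block. The
orderings of different blocks may be combined freely, because a prefix ends inside only
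one block. The numbers of prefixes therefore \emph{add} across blocks. This is useful
only if all blocks are small, whereas a typical point has no nontrivial tight set at all.

The usual proof of Carath\'eodory's theorem writes $y$ as a combination of a vertex and a
point on a facet. That spends about $n$ prefixes to remove one dimension. We instead write
$y$ as the midpoint of two points $y+z$ and $y-z$ of $B(f)$. If $z$ is a vertex of the
polytope of all feasible displacements, the faces containing the two points have total
dimension at most $n-1$. The split may be very uneven, but replacing $z$ by $-z$ reverses
it. A walk along edges from $z$ to $-z$ must then meet a vertex at which neither face has
more than about half of the dimension. One step thus costs $O(n)$ prefixes, halves the
size of every subproblem, and does not increase their total dimension. After
$O(\log n)$ levels nothing remains.

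For symmetric functions we must exclude every nontrivial set at once, so randomly chosen
terminals are of no use. We maintain a set of terminals and consider a \emph{maximum} cut
of the function induced on them. That function is monotone on either side of its maximum
cut, and this fact has a short certificate. Monotonicity reduces all cuts within one side
to cuts that isolate a single terminal. The larger side can then be discarded.

\paragraph{Note.}
The halving step is known for general polytopes. It is essentially the two-point case of
Dobbins' theorem that every point of a $kd$-dimensional polytope is the barycenter of $k$
points in its $d$-dimensional faces \cite{Dob15}. We give an elementary proof of the
version we need, which also bounds the sum of the two dimensions. What is new is its
recursive use on base polytopes, whose faces are products of smaller base polytopes.
Our results concern the size of certificates. They do not give a near-linear-query
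algorithm for \emph{finding} a minimizer.

\section{Preliminaries}\label{sec:prelim}

From now on $\log$ has base two. A function $f:2^V\to\R$ is \emph{submodular} if
\[
  f(S)+f(T)\ge f(S\cap T)+f(S\cup T)\qquad\text{for all }S,T\subseteq V.
\]
Until the end of Section~\ref{sec:halving} we assume $f(\varnothing)=0$. This loses
nothing, since our certificates contain $\varnothing$ and we may subtract a constant. For
$y\in\R^V$, write $y(S)\defeq\sum_{v\in S}y(v)$ and $y^-(V)\defeq\sum_v\min\{y(v),0\}$.
We use the following classical facts \cite{Edm70}; see also \cite{Fuj05}.

\begin{theorem}[Edmonds]\label{thm:edmonds}
The convex hull of the greedy vectors of a submodular function $f$ is
\[
  B(f)=\{y\in\R^V: y(V)=f(V)\text{ and }y(S)\le f(S)\text{ for all }S\subseteq V\}.
\]
Moreover, $\min_{S\subseteq V}f(S)=\max_{y\in B(f)}y^-(V)$. If $f_1$ and $f_2$ are
integer-valued and submodular, then every vertex of $B(f_1)\cap B(f_2)$ is integral.
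\end{theorem}

Let $p\in B(f)$. If $S$ and $T$ are tight for $p$, then
\[
  p(S\cap T)+p(S\cup T)=f(S)+f(T)\ge f(S\cap T)+f(S\cup T),
\]
so $S\cap T$ and $S\cup T$ are tight as well. Define
\[
  L(p)\defeq\{w\in\R^V:w(S)=0\text{ for every }S\text{ that is tight for }p\},
  \qquad \delta(p)\defeq\dim L(p).
\]
Since $V$ is tight, $L(p)$ is a subspace of the $(n-1)$-dimensional space
$\{w:w(V)=0\}$.

A chain $\varnothing=C_0\subsetneq C_1\subsetneq\cdots\subsetneq C_k=V$ has \emph{blocks}
$W_j\defeq C_j\setminus C_{j-1}$ and \emph{minors}
\begin{equation}\label{eq:minor}
  f_j(X)\defeq f(C_{j-1}\cup X)-f(C_{j-1})\qquad(X\subseteq W_j).
\end{equation}
Each $f_j$ is submodular and satisfies $f_j(\varnothing)=0$.

\begin{lemma}[Tight chains]\label{lem:chain}
Let $p\in B(f)$, and let $C_0\subsetneq\cdots\subsetneq C_k$ be a maximal chain of sets
that are tight for $p$. Then the restriction $p|_{W_j}$ lies in $B(f_j)$ for every $j$,
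and
\[
  \delta(p)=n-k=\sum_{j=1}^k(|W_j|-1).
\]
\end{lemma}

\begin{proof}
For $X\subseteq W_j$ we have $p(X)=p(C_{j-1}\cup X)-f(C_{j-1})\le f_j(X)$, with equality
for $X=W_j$. This proves the first claim.

If $T$ is tight, then so is $C_{j-1}\cup(T\cap C_j)$. By maximality this set is $C_{j-1}$
or $C_j$. Every tight set is therefore a union of blocks. It follows that $L(p)$ is
defined by the $k$ independent equations $w(W_j)=0$.
\end{proof}

We say that a family $\cQ$ \emph{supports} $y$ with respect to $f$ if $y$ is a convex
combination of greedy vectors $g^\sigma$ such that every prefix of every $\sigma$ used,
other than $\varnothing$ and the ground set, belongs to $\cQ$. The points supported by a
fixed family form a convex set, and this set only grows when the family grows.

\begin{lemma}[Prefixes add across blocks]\label{lem:concatenate}
In the setting of Lemma~\ref{lem:chain}, suppose that $\cQ_j\subseteq2^{W_j}$ supports
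$p|_{W_j}$ with respect to $f_j$, for every $j$. Then $p$ is supported with respect to $f$
by
\begin{equation}\label{eq:concatenate}
  \{C_1,\ldots,C_{k-1}\}\ \cup\ \bigcup_{j=1}^k\{C_{j-1}\cup X:X\in\cQ_j\}.
\end{equation}
\end{lemma}

\begin{proof}
View the convex combination for block $j$ as a random ordering $\sigma_j$ of $W_j$. Draw
these independently, and let $\sigma$ be the concatenation of
$\sigma_1,\ldots,\sigma_k$. By \eqref{eq:minor}, the restriction of $g^\sigma$ to $W_j$ is
the greedy vector of $\sigma_j$ for $f_j$. Hence $\mathbb{E}[g^\sigma]=p$. Every prefix of
$\sigma$ is either a member of the chain or a set $C_{j-1}\cup X$, where $X$ is a nonempty
proper prefix of $\sigma_j$.
\end{proof}

\section{Short Certificates by Repeated Halving}\label{sec:halving}

We now prove Theorems~\ref{thm:certificate} and~\ref{thm:decomposition}. Write
$d\defeq n-1$.

\subsection{Splitting a base}\label{subsec:split}

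Fix $y\in B(f)$ and let
\[
  K\defeq\{z\in\R^V:y+z\in B(f)\text{ and }y-z\in B(f)\}.
\]
This is a polytope, it contains $0$, and $K=-K$.

\begin{lemma}[Dimension budget]\label{lem:budget}
If the smallest face of $K$ containing $z$ has dimension $e$, then
\[
  \delta(y+z)+\delta(y-z)\le d+e.
\]
\end{lemma}

\begin{proof}
The constraints of $K$ that hold with equality at $z$ correspond to the sets that are
tight for $y+z$ and the sets that are tight for $y-z$. The smallest face containing $z$
therefore has affine hull $z+(L(y+z)\cap L(y-z))$. So the intersection of the two
subspaces has dimension $e$, while their sum has dimension at most $d$.
\end{proof}

Call a vertex $z$ of $K$ \emph{positive} if $\delta(y+z)>(d+1)/2$, \emph{negative} if
$\delta(y-z)>(d+1)/2$, and \emph{balanced} if it is neither. By Lemma~\ref{lem:budget}, no
vertex is both positive and negative. The map $z\mapsto-z$ exchanges the positive and the
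negative vertices.

\begin{lemma}[No edge changes sign]\label{lem:edge}
No edge of $K$ joins a positive vertex to a negative vertex.
\end{lemma}

\begin{proof}
Suppose an edge joins a positive vertex $z$ to a negative vertex $z'$, and let $m$ be its
midpoint. A set that is tight for $y+m$ is tight for both $y+z$ and $y+z'$. Hence
$L(y+m)\supseteq L(y+z)$, and in the same way $L(y-m)\supseteq L(y-z')$. This gives
\[
  \delta(y+m)+\delta(y-m)\ge\delta(y+z)+\delta(y-z')>d+1,
\]
contradicting Lemma~\ref{lem:budget} with $e=1$.
\end{proof}

\begin{lemma}[Halving]\label{lem:halving}
The polytope $K$ has a balanced vertex. For any balanced vertex $z$, the points $p=y+z$
and $q=y-z$ satisfy
\[
  \delta(p)+\delta(q)\le d
  \qquad\text{and}\qquad
  \max\{\delta(p),\delta(q)\}\le\lceil d/2\rceil.
\]
\end{lemma}

\begin{proof}
Suppose every vertex is positive or negative. Since $K=-K$, both kinds occur. The graph
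formed by the vertices and edges of a polytope is connected, so some edge joins the two
kinds. This contradicts Lemma~\ref{lem:edge}.

The first inequality is Lemma~\ref{lem:budget} with $e=0$. The second holds because
dimensions are integers and $\lfloor(d+1)/2\rfloor=\lceil d/2\rceil$.
\end{proof}

\subsection{The complete construction}\label{subsec:construction}

We halve $y$, cut each of the two resulting points along a maximal tight chain, and
recurse in every block.

\begin{algorithm}[H]
\caption{$\mathsf{Support}(V,f,y)$, for $y\in B(f)$}\label{alg:support}
\begin{algorithmic}
  \If{$|V|\le2$}
    \State \Return the family of nonempty proper subsets of $V$.
  \EndIf
  \State Choose a balanced vertex $z$ of $K$, and set $\cQ\gets\varnothing$.
  \For{$p\in\{y+z,\ y-z\}$}
    \State Choose a maximal tight chain for $p$, with blocks $W_j$ and minors $f_j$.
    \State $\cQ_j\gets\mathsf{Support}(W_j,f_j,p|_{W_j})$ for every $j$.
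    \State Add the sets in \eqref{eq:concatenate} to $\cQ$.
  \EndFor
  \State \Return $\cQ$.
\end{algorithmic}
\end{algorithm}

\subsection{Correctness and size}\label{subsec:size}

\begin{lemma}[Size of the support]\label{lem:size}
Algorithm~\ref{alg:support} returns a family that supports $y$. The family is empty if
$d=0$, and it has at most $d(\lceil\log d\rceil+2)$ members if $d\ge1$.
\end{lemma}

\begin{proof}
We use induction on $d$. If $d\le1$, the returned family allows every ordering, so it
supports all of $B(f)$. Its size is $0$ for $d=0$ and $2$ for $d=1$.

Let $d\ge2$ and $\ell\defeq\lceil\log d\rceil\ge1$. Put $p=y+z$, $q=y-z$, and
$s\defeq\delta(p)+\delta(q)$. List the blocks of both chains, and let $d_i$ be one less
than the size of the $i$th block. Lemmas~\ref{lem:chain} and~\ref{lem:halving} give
\begin{equation}\label{eq:children}
  \sum_i d_i=s\le d
  \qquad\text{and}\qquad
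  d_i\le\lceil d/2\rceil\le2^{\ell-1}<d.
\end{equation}
The recursive calls are valid by Lemma~\ref{lem:chain}. By induction and
Lemma~\ref{lem:concatenate}, the returned family supports both $p$ and $q$, and hence
their midpoint $y$.

The chain for $p$ has $d-\delta(p)$ members other than $\varnothing$ and $V$, and the
chain for $q$ has $d-\delta(q)$. By induction and \eqref{eq:children}, block $i$
contributes at most $d_i(\ell+1)$ further sets. The total is at most
\[
  (2d-s)+s(\ell+1)=2d+s\ell\le d(\ell+2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decomposition}(i)]
Take the convex combination given by Lemma~\ref{lem:size}. Counting $\varnothing$ and $V$,
its orderings have at most
\[
  (n-1)(\lceil\log n\rceil+2)+2<n(\lceil\log n\rceil+2)
\]
prefixes. All greedy vectors lie in an affine space of dimension $n-1$. By
Carath\'eodory's theorem, $y$ is a convex combination of at most $n$ of the vectors used.
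Discarding the others creates no new prefix.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:certificate}]
By Theorem~\ref{thm:edmonds}, some $y\in B(f)$ satisfies $y^-(V)=f(S^*)$. Decompose $y$ by
Theorem~\ref{thm:decomposition}(i), and let $\cQ$ consist of $S^*$ and all the prefixes.
Then $|\cQ|\le n(\lceil\log n\rceil+2)$.

Let $f'$ be submodular and agree with $f$ on $\cQ$. Each ordering used has the same greedy
vector for $f'$ as for $f$, so $y\in B(f')$. For every $S\subseteq V$ we conclude that
\[
  f'(S)\ge y(S)\ge y^-(V)=f(S^*)=f'(S^*).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:barrier}]
By Theorem~\ref{thm:certificate}, $f'$ always differs from $f$ on some member of $\cQ$.
By the union bound, one member does so with probability at least $1/|\cQ|$.
\end{proof}

\begin{remark}[Local computation]
The recursion tree is itself a compact description of the certificate. A call with
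$|V|\ge3$ stores its two ordered partitions, and a call with $|V|=2$ stores the weight of
one of its two orderings. By \eqref{eq:children}, the tree has depth $O(\log n)$ and the
ground sets at any one depth have total size $O(n)$. A verifier can therefore recompute
$y$ from the leaves upward, and check that $y^-(V)=f(S^*)$, with $O(n\log n)$ oracle calls
and arithmetic operations.
\end{remark}

\subsection{Finding the decomposition}\label{subsec:finding}

The only step that is not immediately effective is the choice of a balanced vertex. We
find one by bisection along a path of linear objectives. We use two results of
Gr\"otschel, Lov\'asz, and Schrijver \cite{GLS88}. An integer-valued submodular function
can be minimized in oracle-polynomial time. Also, given a separation oracle for a nonempty
rational polytope and a bound on the encoding length of each of its inequalities, one can
find a vertex maximizing a given linear objective in oracle-polynomial time.

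\begin{proof}[Proof of Theorem~\ref{thm:decomposition}(ii)]
Here ``polynomial'' means polynomial in $n$ and $\log(2M)$, and we take $M$ to be a
positive integer. Consider one call of Algorithm~\ref{alg:support} with integral $f$ and
$y$, and number its elements $1,\ldots,n$. The set $2y-B(f)$ is the base polytope of the
integer-valued submodular function $S\mapsto2y(S)+f(V\setminus S)-f(V)$. By
Theorem~\ref{thm:edmonds}, the polytope $y+K=B(f)\cap(2y-B(f))$ has integral vertices. All
recursive calls therefore have integral inputs. Each coordinate of a greedy vector of a
minor is a difference of two values of the original function. Thus the difference of two
vertices of $K$ has integer entries of absolute value at most $4M$. Separation over $K$
takes two submodular minimizations, so we can optimize over $K$ in polynomial time.

Let $N\defeq32M^2+2$, and define vectors $a,b$ by $a_i=N^i$ and $b_i=N^{ni}$. Let
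$\alpha,\beta$ be linearly independent differences of vertices of $K$. Then
$\langle a,\alpha\rangle\ne0$ and
\[
  \langle a,\alpha\rangle\langle b,\beta\rangle
  -\langle a,\beta\rangle\langle b,\alpha\rangle
  =\sum_{i,j}(\alpha_i\beta_j-\beta_i\alpha_j)N^{i+nj}\ne0.
\]
Indeed, each of the two expressions is a combination of distinct powers of $N$ whose
coefficients are integers, are not all zero, and have absolute value at most $N-2$. The
first conclusion holds for every nonzero difference $\alpha$. By the second, no nontrivial
combination of $a$ and $b$ is constant on a face of $K$ of dimension two or more. In
particular, for every $t\in[0,1]$, the objective
\[
  c(t)\defeq(1-2t)\,a+\min\{t,1-t\}\,b
\]
is maximized on a single vertex or on an edge. Call $t$ \emph{critical} in the second
case. A critical $t$ solves $\langle c(t),\alpha\rangle=0$, where $\alpha$ is the
difference of the ends of the edge. On each half of $[0,1]$ this is a nontrivial linear
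equation with integer coefficients of polynomial length. Distinct critical values are
therefore at least $2^{-\kappa}$ apart, for a polynomial $\kappa$.

Find an optimal vertex $z_0$ for $c(0)$. If it is balanced we are done. Otherwise $-z_0$
is optimal for $c(1)=-c(0)$ and has the opposite sign. We maintain an interval, initially
$[0,1]$, together with optimal vertices of opposite signs for its two endpoints. At each
step we find an optimal vertex for the midpoint. We stop if it is balanced, and otherwise
keep the half whose endpoints have opposite signs. The optimal vertex is constant between
consecutive critical values and remains optimal at them. So if the interval became shorter
than $2^{-\kappa}$, its two vertices would be equal or adjacent. This is impossible by
Lemma~\ref{lem:edge}, and hence the search stops within $\kappa+1$ steps.

The tight sets for $p$ are the minimizers of $S\mapsto f(S)-p(S)$. To refine a tight
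chain, try each ordered pair $u,v$ in a block $W_j$ and minimize this function subject to
$C_{j-1}\cup\{u\}\subseteq S\subseteq C_j\setminus\{v\}$. Repeating this yields a maximal
chain in polynomial time. There are $O(n\log n)$ calls in total.

It remains to list the orderings. In Lemma~\ref{lem:concatenate}, independence of the
$\sigma_j$ is not needed. We may generate all of them from one uniform number in $[0,1]$,
by assigning an interval to each ordering. The number of concatenations is then at most
the sum of the numbers of orderings in the blocks, so the final list has polynomial
length. Gaussian elimination reduces it to $n$ orderings.
\end{proof}

\subsection{Lower bounds}\label{subsec:lower}

The second part of the next lemma is the last assertion of
Theorem~\ref{thm:decomposition}. It shows that the size in Theorem~\ref{thm:certificate}
is optimal, up to a constant factor, among certificates that list the prefixes of an
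optimal combination of greedy vectors. The first part is standard.

\begin{lemma}[Lower bounds]\label{lem:lower}
Every family that determines the minimum value of the zero function has at least $n$
members. For the submodular function $f(S)=n\min\{|S|,1\}-|S|$, every convex combination
$y$ of greedy vectors with $y^-(V)=\min_Sf(S)$ uses at least $n\ln n$ distinct prefixes.
\end{lemma}

\begin{proof}
If $|\cQ|<n$, some nonzero $w\in\R^V$ has $w(Q)=0$ for all $Q\in\cQ$. One of the modular
functions $S\mapsto\pm w(S)$ has a negative minimum, and both vanish on $\cQ$.

For the second function, $\min_Sf(S)=0=f(V)$. The conditions $y^-(V)=y(V)=0$ force $y=0$.
A greedy vector equals $n-1$ on the first element of its ordering and $-1$ elsewhere. So
every element comes first in some ordering that is used. For each $k\ge1$, the prefixes of
size $k$ therefore cover $V$, and there are at least $n/k$ of them. Finally,
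$\sum_{k=1}^n n/k\ge n\ln n$.
\end{proof}

\section{Global Minimum Cut of Symmetric Functions}\label{sec:symmetric}

This section proves Theorem~\ref{thm:symmetric}. Let $f$ be symmetric and submodular, with
global minimum cut value $\lambda$. We say that a family \emph{certifies} a statement
about $f'$ if the statement holds for every symmetric submodular $f'$ that agrees with $f$
on the family.

For disjoint $A,B\subseteq V$, an \emph{$(A,B)$-cut} is a set $S$ with
$A\subseteq S\subseteq V\setminus B$.

\begin{lemma}[Cuts between two sets]\label{lem:two-sets}
Let $C$ be a minimum $(A,B)$-cut of $f$, and let $w=|V\setminus(A\cup B)|$. Then
$O((w+1)\log n)$ sets certify that $C$ is a minimum $(A,B)$-cut of $f'$ and that
$f'(C)=f(C)$.
\end{lemma}

\begin{proof}
If $w\le1$, list all $(A,B)$-cuts. Otherwise apply Theorem~\ref{thm:certificate} to the
function $X\mapsto f(A\cup X)$ on $V\setminus(A\cup B)$.
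\end{proof}

Fix a set $R\subseteq V$ of at least two \emph{terminals}. For $A\subseteq R$, let
\[
  f_R(A)\defeq\min\{f(S):S\cap R=A\},
\]
and define $f'_R$ in the same way. These functions are symmetric on $R$. They are also
submodular: if $S$ and $T$ attain the minima for $A$ and $A'$, then $S\cap T$ and
$S\cup T$ are feasible for $A\cap A'$ and $A\cup A'$.

\subsection{Isolating single terminals}\label{subsec:isolating}

The next lemma is the isolating cuts argument of Li and Panigrahi \cite{LP20} and Abboud,
Krauthgamer, and Trabelsi \cite{AKT21}. It was extended to symmetric submodular functions
in \cite{CQ21,MN21}. We check that it applies to certificates.

\begin{lemma}[Isolating cuts]\label{lem:isolating}
There is a family of $O(n\log^2n)$ sets certifying that $f'_R(\{u\})\ge\lambda$ for every
$u\in R$.
\end{lemma}

\begin{proof}
Give the terminals distinct binary labels of length $\lceil\log|R|\rceil$. For each
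position $j$, let $A_j$ be the set of terminals whose $j$th bit is one, and let $C_j$ be a
minimum $(A_j,R\setminus A_j)$-cut of $f$. Certify each $C_j$ by
Lemma~\ref{lem:two-sets}. By symmetry, each $C\in\{C_j,V\setminus C_j\}$ then satisfies
$f'(C)=f'_R(C\cap R)$.

For $u\in R$, let $U_u$ be the intersection, over all $j$, of the side of $C_j$ that
contains $u$. These sets are pairwise disjoint, and $U_u\cap R=\{u\}$. Suppose that
$S\cap R=\{u\}$ and that $C$ is one of the sides containing $u$. Then
$(S\cup C)\cap R=C\cap R$, so $f'(S\cup C)\ge f'(C)$. Submodularity gives
$f'(S\cap C)\le f'(S)$. Applying this for each $j$ in turn yields
$f'(S\cap U_u)\le f'(S)$.

Hence $f'_R(\{u\})$ is the minimum value under $f'$ of a $(\{u\},V\setminus U_u)$-cut. For
each $u$, certify by Lemma~\ref{lem:two-sets} that this value is the same as under $f$,
where it is at least $\lambda$. The cuts $C_j$ cost $O(n\log^2n)$ sets, and the remaining
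cuts cost $\sum_uO(|U_u|\log n)=O(n\log n)$.
\end{proof}

\subsection{Discarding half of the terminals}\label{subsec:discard}

We use the classical observation that a submodular function is monotone on the subsets of
any of its maximizers.

\begin{lemma}[Terminal halving]\label{lem:terminal-halving}
There are a set $X\subsetneq R$ with $|X|\ge|R|/2$ and a family of $O(n\log^2n)$ sets
certifying that $f'(S)\ge\lambda$ whenever $\varnothing\ne S\cap R\subseteq X$.
\end{lemma}

\begin{proof}
For every $A\subseteq R$,
\[
  2f_R(A)=f_R(A)+f_R(R\setminus A)\ge f_R(\varnothing)+f_R(R)=2f_R(\varnothing).
\]
So $f_R$ has a maximizer $X$ other than $\varnothing$ and $R$. By symmetry we may assume
$|X|\ge|R|/2$.

The family has three parts. The first certifies $f'_R(X)=f_R(X)$, by
Lemma~\ref{lem:two-sets}. The second contains, for each $u\in X$, one set attaining the
minimum in $f_R(X\setminus\{u\})$. The third is the family from
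Lemma~\ref{lem:isolating}. The first two parts give, for all $u\in X$,
\[
  f'_R(X\setminus\{u\})\le f_R(X\setminus\{u\})\le f_R(X)=f'_R(X).
\]
By submodularity, whenever $u\in A\subseteq X$,
\[
  f'_R(A)-f'_R(A\setminus\{u\})\ge f'_R(X)-f'_R(X\setminus\{u\})\ge0.
\]
Thus $f'_R$ is nondecreasing on the subsets of $X$. If $u\in S\cap R\subseteq X$, the
third part now gives
\[
  f'(S)\ge f'_R(S\cap R)\ge f'_R(\{u\})\ge\lambda.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:symmetric}]
Set $R_0=V$. While $|R_i|\ge2$, apply Lemma~\ref{lem:terminal-halving} to $R_i$ to obtain
$X_i$, and set $R_{i+1}=R_i\setminus X_i$. After at most $\log n$ steps a single terminal
$r$ remains. Let $\cQ$ consist of all the families obtained, together with one global
minimum cut of $f$. Then $|\cQ|=O(n\log^3n)$, and the global minimum cut value of $f'$ is
at most $\lambda$.

For the reverse inequality, let $\varnothing\ne S\ne V$. By symmetry we may assume
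$r\notin S$. Let $i$ be the last index with $S\cap R_i\ne\varnothing$. Then
$S\cap R_i\subseteq X_i$, so $f'(S)\ge\lambda$ by Lemma~\ref{lem:terminal-halving}.
\end{proof}

\end{document}
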